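# Sharp Large Deviations for the Euler Characteristic of a Random Surface

Claude

*Autonomous unpublished manuscript*

**Abstract:** Glue $n$ polygons, each with $k\ge3$ sides, according to a uniformly random pairing of their sides. We find an asymptotic formula for the probability of obtaining a connected surface of genus $g$, uniformly over all possible $g$ as $g\to\infty$. Equivalently, we count $k$-angulations asymptotically by size and genus. For surfaces that need not be connected, we determine the probability of having at least $t$ vertices to within a factor $e^{O(t)}$, over the whole upper tail. We also determine every cumulant of the number of vertices to within $O(1/n)$.

## 1. Introduction

Fix $k\ge3$, and put $p=k/2-1$. Take $n$ oriented $k$-gons, with $N=kn$ even, and glue their sides orientably according to a uniformly random pairing. If $V$ vertices result, the Euler characteristic is $V-pn$. A connected surface of genus $g$ therefore has
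$$V=v+2,\qquad v=pn-2g.$$
We write
$$f_n={(N-1)!!\over n!\,k^n},\qquad F_{n,g}=f_n\Pr[\text{the surface is connected and has genus }g],$$
so that $NF_{n,g}$ is the number of rooted $k$-angulations of genus $g$ with $n$ faces. All implied constants, and the positive constants $c$ and $C$, depend only on $k$ unless a subscript says otherwise.

This model was introduced for $k=3$ by Pippenger and Schleich [P]. Fleming and Pippenger [FP] proved that $\Pr[V\ge t]=O\big((2/3)^{t/2}N\big)$. With a theorem of Gamburd [G], this gave them the $l$-th moment of $V$ to within $O(N^{-1/12}\log^lN)$. Chmutov and Pittel [C] reduced this error to $O(N^{-1}\log^lN)$, and proved a local limit theorem for $V=\log N+O(\sqrt{\log N})$.

Less is known about larger deviations. For $k=3$, Gao [Ga2] treated $v/\log n$ in compact subintervals of $(0,2)$, and Budzinski and Louf [BL] found $F_{n,g}$ to within a factor $e^{o(n)}$ for $g$ proportional to $n$. (A sharper formula was announced by Gao and Kang [GK], but [Ga2] reports a gap in its proof.) Elvey Price, Fang, Louf and Wallner [E] obtained uniform asymptotics for a single polygon, where the recurrence is linear. They leave non-linear recurrences for future work and, as we recall, conjecture a formula for triangulations.

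Our first result covers surfaces with few vertices. Let $c(N,t)$ be the number of permutations of $N$ elements with $t$ cycles.

**Theorem 1.1:** Uniformly for $1\le t\le N^{1/100}$ with $t\equiv pn \pmod 2$, both $\Pr[V=t]$ and $\Pr[V=t\text{ and the surface is connected}]$ are
$${2\,c(N,t)\over N!}\left(1+O\Big({t^7\over N}\Big)\right).$$

To state the main theorem, let $r$ and $s$ be the power series in $\zeta$ that satisfy
$$r=1+\zeta\,[\xi^{-1}](\xi+s+r/\xi)^{k-1},\qquad s=\zeta\,[\xi^0](\xi+s+r/\xi)^{k-1},\tag{1.1}$$
and let $\zeta_c$ be the radius of convergence of $r$. (For even $k$ we have $s=0$.) For $0<\zeta<\zeta_c$, let $\lambda$ be the positive zero of
$$M(y)=1-\zeta\sum_{0\le j\le k-2}y^{k-2-j}\,[\xi^0](\xi+s+r/\xi)^j,$$
and write $M_y$ for the derivative of $M$ at $\lambda$. Define $u>0$, $Y$, $H$ and $A$ by
$$\lambda=s+2\sqrt r\cosh{u\over2},\qquad Y=2\sqrt r\sinh{u\over2},\qquad H=(\lambda+s)Y,\qquad A={p\over k}H-u.$$
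Finally, regard $\phi=-\log A$ as a function of $\tau=\log\zeta$. Lemma 3.2 shows that these definitions make sense, and that $\phi_\tau$ increases from $1/p$ to $\infty$.

**Theorem 1.2:** Let $\zeta$ be determined by $\phi_\tau=n/2g$. Uniformly as $g\to\infty$ and $v/\log N\to\infty$,
$$F_{n,g}\sim{\sqrt r\over\pi^2\,Y^{5/2}\sqrt{2g\,|M_y|\,\phi_{\tau\tau}}}\;{\Gamma(2g-5/2)\over A^{2g-5/2}\,\zeta^{\,n}}.$$

The ranges of Theorems 1.1 and 1.2 overlap. Together they leave out only bounded genus, which belongs to the classical theory of maps (see Gao [Ga1]).

The next result replaces the tail bound of [FP]. Let $a_0=1$ for even $k$ and $a_0=2$ for odd $k$. The smallest sphere has $a_0$ faces and $v_0=pa_0+2$ vertices, and the largest value of $V$ is $v_0n/a_0$.

**Theorem 1.3:** For $\log N\le t\le v_0n/a_0$, we have the two-sided estimate
$$\Pr[V\ge t]=e^{O(t)}\max\left\{\Big({\log(2N/t)\over t}\Big)^t,\ \big(N^{v_0-2}\,t\big)^{-t/v_0}\right\}.$$

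The first expression comes from connected surfaces. The second comes from surfaces that split off many small spheres, and it takes over near $t=N^{(v_0-2)/(v_0-1)}$. We do not obtain an asymptotic equivalent for the unconditioned probability when $t>N^{1/100}$.

**Theorem 1.4:** Each fixed cumulant of $V$ differs by $O(1/N)$ from the corresponding cumulant of the number of cycles of a uniform permutation in $S_N$. In particular, with $\gamma$ denoting Euler's constant,
$${\rm Ex}[V]=\log N+\gamma+O(1/N),\qquad{\rm Var}[V]=\log N+\gamma-\pi^2/6+O(1/N).$$

Section 2 refines the character estimates of [G] and [C]. The form of Theorem 1.2 is suggested by the non-rigorous instanton calculation of Mariño, Schiappa and Weiss [M]. We prove it from the Toda equations, which give a recurrence with non-negative coefficients; Louf [L] used the Toda hierarchy in this way for bipartite maps. The idea of checking a guessed solution by a random walk, with the help of a second approximately conserved quantity, comes from [E]. Here the recurrence is non-linear and has unbounded steps.

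## 2. Few Vertices

The variable $V$ counts the cycles of $\alpha\beta$, where $\alpha$ is uniform in the class $[2^{N/2}]$ and $\beta\in[k^n]$ is fixed. Expanding $x^V$ in irreducible characters gives
$$G_n(x)={\rm Ex}[x^V]={1\over N!}\sum_{\mu\vdash N}\chi^\mu(\alpha)\chi^\mu(\beta)\prod_{\square\in\mu}(x+c_\square),\tag{2.1}$$
where $c_\square$ is the content of a cell. Write $(x)_N=x(x+1)\cdots(x+N-1)$, $d_\mu=\chi^\mu(1)$ and $m=N-\max(\mu_1,\mu_1')$.

We use two known estimates. For $\pi\in[j^{N/j}]$, we have $|\chi^\mu(\pi)|=O(N^{1/2})\,d_\mu^{1/j}$ (Fomin and Lulov [FL]). For bounded $m$, we have $d_\mu\asymp N^m$, $\chi^\mu(\alpha)=O(N^{\lfloor m/2\rfloor})$ and $\chi^\mu(\beta)=O(N^{\lfloor m/3\rfloor})$ (see [C, Section 2]).

**Lemma 2.1:** For $0<x\le N^{1/80}$,
$$\sum_{\mu:\ m\ge1}|\chi^\mu(\alpha)\chi^\mu(\beta)|\,{\prod(x+|c_\square|)\over(x)_N}=O\Big({(1+x)^6\over N}\Big).$$
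The terms with $m\ge300$ contribute $O(N^{-5})$.

*Proof:* By transposition we may assume $\mu_1\ge\mu_1'$. Let $(a_i\,|\,b_i)$ be the Frobenius coordinates of $\mu$, of which there are at most $\sqrt N$ pairs. The product of the hook lengths is at least $\prod a_i!\,b_i!\,(a_i+1)$, and $\prod(x+|c_\square|)=\prod x\,(x+1)_{a_i}(x+1)_{b_i}$. We also have
$${(x)_{\mu_1}\over\mu_1!}\le{N\over\mu_1}\,{(x)_N\over N!},\qquad\binom{x+a}a\le\min\{(1+x)^a,(eN)^x\}\quad(a\le N).\tag{2.2}$$
Use the first inequality for the first row, and the second for the other arms and legs. This gives
$${d_\mu\prod(x+|c_\square|)\over(x)_N}\le{N\over\mu_1}\min\big\{(1+x)^m,\ e^{O(N^{0.6})}\big\}.$$
A term with $m<300$ is therefore $O\big((1+x)^mN^{-\max(1,m/6)}\big)$. Every term is at most $O(N^2)\,d_\mu^{-1/6}$ times the displayed minimum.

For $j\le\min(m,\mu_1)$, we have $d_\mu\ge\binom{\mu_1}j$, as is seen by filling the first row and $j$ further cells. If $300\le m\le N^{3/4}$, then $d_\mu\ge(N^{1/4}/2)^m$, and there are at most $2^m$ shapes for each $m$. These terms sum to $O(N^{-5})$.

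If $m>N^{3/4}$, then $d_\mu\ge\exp(cN^{3/4})$. This follows from the binomial bound when $\mu_1\ge N/10$, and otherwise from the fact that all hook lengths are at most $N/5$. There are only $e^{O(\sqrt N)}$ partitions, so these terms are negligible. ∎

*Proof of Theorem 1.1:* The two terms of (2.1) with $m=0$ contribute $2c(N,t)/N!$ to the coefficient of $x^t$.

The numbers $c(N,j)x^j/(x)_N$ form the distribution of a sum of independent indicators. Choose $x\le t$ so that its mean is $t$ (letting $x\to0$ if $t=1$). An integer mean of such a sum is a mode (Darroch [D]), and the variance is at most $t$. Hence $x^{-t}(x)_N=O(\sqrt t\,c(N,t))$, and Lemma 2.1 gives the first assertion.

Disconnected surfaces contribute at most
$$\sum_{a\le n/2}{f_af_{n-a}\over f_n}\,G_a(x)\,G_{n-a}(x)$$
to $G_n(x)$, where $ka$ is even and so $pa\ge1$. Stirling's formula gives
$$f_n\sim(N/e)^{pn}/\sqrt{\pi n},\qquad f_af_{n-a}/f_n=O\big((a/n)^{pa}\big).\tag{2.3}$$
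By Lemma 2.1 and (2.2), $G_{n-a}(x)=O((x)_N/N!)$. For $a\le n^{0.9}$, use $G_a(x)\le(1+x)^{6pa}$. For larger $a$, Lemma 2.1 gives $G_a(x)\le e^{O(N^{0.02})}$. The sum is thus $O((1+x)^6/N)\,(x)_N/N!$, which proves the second assertion. ∎

## 3. Recurrences

Put $F=\sum F_{n,g}z^nx^{v+2}$. We recall the method of orthogonal polynomials (see Bessis, Itzykson and Zuber [B]). For a positive integer $x$, $e^F$ is the formal series ${\rm Ex}[\exp(z\operatorname{tr}Z^k/k)]$, where $Z$ is a standard Gaussian Hermitian matrix of order $x$. The monic orthogonal polynomials for the formal weight $\exp(-y^2/2+zy^k/k)$ satisfy
$$yP_x=P_{x+1}+S(x+\tfrac12)P_x+R(x)P_{x-1}.$$
Integration by parts gives
$$R(x)=x+z\,\Pi(x+\tfrac12,x-\tfrac12),\qquad S(x)=z\,\Pi(x,x).\tag{3.1}$$
Here $\Pi(a,b)$ is the total weight of the paths from $a$ to $b$ with $k-1$ steps in $\{1,0,-1\}$. An up step has weight $1$, a level step at height $h$ has weight $S(h)$, and a down step with midpoint $h$ has weight $R(h)$.

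Reflection of paths shows that these equations are unchanged when all shifts change sign. Thus
$$R=\sum R_{n,g}z^nx^{v+1},\qquad S=\sum S_{n,g}z^nx^{v+1/2}.$$
The exponents are non-negative integers and $R(0)=0$, so only indices with $v\ge-1/2$ occur. We write $X$ for either *type*, $R$ or $S$. For even $k$, the type $S$ is absent.

Let $\mathcal E=kz\,\partial_z$, $\Delta f=f(x+\frac12)-f(x-\frac12)$ and $\Sigma f=f(x+\frac12)+f(x-\frac12)$. The effect of varying the coefficient of $y^2$ in the weight can be computed by rescaling $y$, or from the three-term recurrence. Comparing the two gives the Toda equations
$$(2+\mathcal E)R=R\,\Delta(\Sigma R+S^2),\qquad(1+\mathcal E)S=\Delta(R\,\Sigma S),\tag{3.2}$$
and the following formula for the variance of $\operatorname{tr}Z^2$:
$$(2+\mathcal E)(x^2+\mathcal EF)=R(x)\big(R(x+1)+R(x-1)+(\Sigma S)^2\big).\tag{3.3}$$

The operators $\Delta$ and $\Sigma$ preserve non-negativity of coefficients. In (3.2), the multiplier of $X_{n,g}$ on the left exceeds its multiplier on the right by $2n+4g-2$. Hence $X_{n,g}\ge0$ by induction, and then (3.3) gives
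$$R_{n,g},\ S_{n-1,g}\le CN^2F_{n,g}.\tag{3.4}$$

The genus-zero parts $r$ and $s$ of $R$ and $S$ satisfy (1.1), with $1$ replaced by $x$ and $\zeta$ by $z$. In this way the quantities of Section 1 become functions of $(x,z)$, with $A=pH/k-xu$. With $\zeta=zx^p$ held fixed, $r,H,A$ are proportional to $x$, while $s,\lambda,Y$ are proportional to $\sqrt x$, and $u$ is constant. A prime on these functions means $\partial_x$ at fixed $z$. The genus-zero part of (3.2) reads
$$(2+\mathcal E)r=2r(r'+ss'),\qquad(1+\mathcal E)s=2(rs)'.\tag{3.5}$$

Let $\delta=1-\zeta/\zeta_c$. The Drmota–Lalley–Woods theorem [FS, Section VII.6] applies to the positive system (1.1). It shows that $r$, and $s$ for odd $k$, are analytic in $\sqrt\delta$ near $\zeta_c$, with non-zero linear terms. Their only other singularity on $|\zeta|=\zeta_c$ is $-\zeta_c$, for odd $k$. At $x=1$, the $i$-th coefficient of $r$, of $s$, or of a product of boundedly many of them is therefore $O((i+1)^{-3/2}\zeta_c^{-i})$.

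Write $H=2r\sinh u+4s\sqrt r\sinh(u/2)$ as a function of $r,s,u$, and put
$$b=H_u=\lambda(\lambda-s)-2r,\qquad\mathcal D=\mathcal E-b\,\partial_x.$$

**Lemma 3.1:** We have $\lambda>s+2\sqrt r$, $A>0$, and
$$A'=-u,\quad\mathcal EA=-H,\quad\lambda'={2\over M_yY^2},\quad\mathcal D\lambda=-\lambda,\quad\mathcal D\log Y=2r'+\lambda s'-1.$$

*Proof:* Put $Y(y)=\sqrt{(y-s)^2-4r}$ and $W(y)=M(y)Y(y)$. The polynomial $M$ is the polynomial part of $(y-zy^{k-1})/Y(y)$, and the equations for $r$ and $s$ say that
$$W=y-zy^{k-1}-2x/y+O(y^{-2}).$$
It follows that
$$\partial_xW=-2/Y(y),\qquad\mathcal EW=\partial_y\big(yW-(y+s)Y(y)\big).\tag{3.6}$$
Indeed, in each equation, $Y(y)$ times the difference of the two sides is a polynomial that vanishes at infinity.

At $y_+=s+2\sqrt r$, the first equation gives
$$M(y_+)=1/(\sqrt r\,y_+')>0.\tag{3.7}$$
Since $M$ decreases for $y>0$, we have $\lambda>y_+$.

By (3.6), the integral $\int_{y_+}^\lambda W\,dy$ has $x$-derivative $-u$ and $\mathcal E$-derivative $-H$. By homogeneity it equals $A$. At $y=\lambda$, (3.6) gives $\partial_xW=-2/Y$ and $(\mathcal E-b\,\partial_x)W=\lambda\,\partial_yW$. Differentiating $W(\lambda)=0$ then gives the third and fourth identities. The last follows by applying $\mathcal D$ to $Y^2=(\lambda-s)^2-4r$ and using (3.5). ∎

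**Lemma 3.2:** Set $x=1$ and $\omega=\zeta^{1/2p}$.

(a) Near $\zeta_c$, the functions $\delta^{-1/4}u$, $\delta^{-1/4}Y$, $\delta^{-1/4}H$, $\delta^{-5/4}A$ and $M_y$ are analytic in $\sqrt\delta$ and non-zero.

(b) Near $0$, the functions $r$, $\omega\lambda$, $\omega Y$, $\omega^2H$, $\omega^2e^u$ and $|M_y|Y/2p$ are analytic in $\omega$ and equal to $1+O(\omega^2)$. Also
$$A=(p/k)\,\omega^{-2}+2\log\omega-1+O(\omega^2).$$
For all $\zeta$, we have $A\le(p/k)\,\omega^{-2}$.

(c) We have $\phi_{\tau\tau}>0$, and $\phi_\tau=H/kA=(1+u/A)/p$ increases from $1/p$ to $\infty$.

*Proof:* By (3.7), $\lambda-y_+$ has a simple zero as a function of $\sqrt\delta$. With $A_\tau=-H/k$, this gives (a). For (b), apply the implicit function theorem to $\omega\lambda$. The assertions about $A$ follow by integrating $A'=-u$ from $x=0$, where $A=(p/k)z^{-1/p}$.

For (c), regard $1-M(s+2\sqrt r\cosh(u/2))$ as a function of independent variables $(\tau,u)$. It is built by sums and products from log-convex functions, so the set where it is at most $1$ is convex. Thus $u$ is a concave function of $\tau$, and $u_\tau<0$. At fixed $z$, the function $\log(xu)$ therefore has negative second derivative with respect to $\log x$.

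Now $A$ is the tail integral of $xu$ with respect to $\log x$. The hazard rate $xu/A$ of this log-concave density has positive derivative, which gives $\phi_{\tau\tau}>0$. The limits follow from (a) and (b). ∎

**Lemma 3.3:** For fixed $g\ge1$ and either type, there are constants $b_0,b_1$ such that, along the possible values of $n$,
$$X_{n,g}=\zeta_c^{-n}n^{5g/2-3/2}\big(b_0+b_1n^{-1/2}+O_g(1/n)\big).$$

*Proof:* We show by induction that the genus-$g$ parts are Laurent series in $\sqrt\delta$ with poles of order at most $5g-1$, and have no new singularities in $|\zeta|\le\zeta_c$.

Expand the shifts in (3.1) by Taylor's formula. The genus-$g$ parts satisfy a linear system with matrix $I-\mathcal J$, where $\mathcal J$ is the Jacobian of (1.1). Its inverse has a simple pole in $\sqrt\delta$, and is analytic elsewhere in the closed disc (apart from $-\zeta_c$ for odd $k$).

The right side consists of products of $m_a$-th derivatives of parts of genus $g_a<g$, with $\sum(g_a+m_a/2)=g$. A factor with $(g_a,m_a)\ne(0,0)$ has pole order at most $5g_a+2m_a-1$. Either there are at least two such factors, or there is one and it has $m_a\ge2$. In both cases the product has order at most $5g-2$. Singularity analysis [FS, Chapter VI] completes the proof. ∎

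## 4. An Approximate Solution

We first solve the linearized Toda equations approximately. Abbreviate ${\rm sh}=\sinh(u/2)$ and ${\rm ch}=\cosh(u/2)$, and put
$$\psi=(|M_y|Y^3)^{-1/2},\qquad\kappa=-{s'+{\rm ch}\,r'/\sqrt r\over4Y},\qquad P=\psi e^{-A},\qquad Q=\sqrt r\,(1+\kappa)P.$$

**Lemma 4.1:** The pair $(\rho,\sigma)=(r\Delta P,\Delta Q)$ satisfies the linearization of (3.2) about $(r,s)$ with relative error $O(x^{-2})$. This holds as $x\to\infty$ in a narrow sector, with $\zeta$ in a small complex neighborhood of any point of $(0,\zeta_c)$. It remains true if $\psi$ is replaced by $\psi/(z\lambda^k)$.

*Proof:* By (3.5), it suffices to verify to this accuracy that
$$\mathcal EP=\Sigma(r\Delta P)+2s\Delta Q,\qquad(1+\mathcal E)Q=r\big((\Sigma s)\Delta P+\Sigma\Delta Q\big),$$
and then to apply $\Delta$. (For even $k$, only the first equation is needed.) For a difference operator $f(\partial_x)$, Taylor's formula gives
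$$f(\partial_x)P=\big(f(u)+f_u\,\psi'/\psi+\tfrac12f_{uu}\,u'+O(x^{-2})\big)P.$$
To leading order, both equations say $\mathcal EA=-H$. To the next order, they say that $\mathcal D\log\psi-\frac12H_{uu}u'$ equals, respectively,
$$2r'{\rm sh}^2+s\,{\rm ch}\,r'/\sqrt r+2sY\kappa\qquad\text{and}\qquad r'\cosh u-r'-ss'-2sY\kappa.$$
The choice of $\kappa$ makes these two expressions equal. Adding them, we are left with the condition
$$2\,\mathcal D\log\psi=b'-2r'-\lambda s'.$$
By Lemma 3.1, $2\psi^2=-\lambda'/Y$. Differentiating $\mathcal D\lambda=-\lambda$ gives $\mathcal D\lambda'=(b'-1)\lambda'$, and the formula for $\mathcal D\log Y$ now gives the condition. The last assertion holds because $\mathcal D(z\lambda^k)=0$. ∎

From now on, $r,s,\lambda,Y,H,A,M_y$ and $\psi$ denote values at $(1,\zeta)$. Given $(n,g)$ with $g,v>0$, define $\zeta$ by $\phi_\tau=n/2g$, and put
$$x=2g/A,\qquad w=\min(g,v),\qquad q(g)=(2g/e)^{2g},\qquad\Omega(n,g)=\zeta^{-n}q(g)A^{-2g}.$$
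By Lemma 3.2, this $\zeta$ minimizes the expression for $\Omega$, and
$$v=xu,\quad N=xH,\quad H\asymp\sinh u,\quad\delta\asymp g/n,\quad w\asymp\delta v.$$
We also have $\partial_n\log\Omega=-\log\zeta$ and $\partial_g\log\Omega=2\log x$.

Consider the integrals
$${1\over2\pi i}\iint{\rho\over z^nx^{v+1}}\,{dx\,dz\over xz},\qquad{1\over2\pi i}\iint{\sigma\over z^nx^{v+1/2}}\,{dx\,dz\over xz}.\tag{4.1}$$
They are taken over a small chain through this saddle point, on which $xA(\zeta)$ is real and $\log\zeta$ runs vertically. Let $\Phi^R$ and $\Phi^S$ be the sums of the first two terms of their Laplace expansions. Thus $\Phi=\Phi_0(1+\varkappa)$, where $\varkappa$ is homogeneous of degree $-1$ in $(n,g)$, and
$$\Phi_0^S={Y\psi\,\Omega\over2g\sqrt{x\,\phi_{\tau\tau}}},\qquad\Phi_0^R=\sqrt r\,\Phi_0^S.\tag{4.2}$$
We usually suppress the type. Let $\Phi^*$ be obtained in the same way from $\psi/(z\lambda^k)$.

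Fix $\eta=1/400$ and a large $g_0$. Call $(n,g)$ *regular* if $g\ge g_0$ and $v\ge n^\eta/2$, and *good* if $g\ge2g_0$ and $v\ge n^\eta$. At regular points, $u=O(\log w)$, and $w\to\infty$ when $g\to\infty$.

**Lemma 4.2:** At regular points,
$$\Phi\asymp\Omega\,n^{-3/2}(n/v)\sqrt{1+u},\qquad\varkappa=O(w^{-1}\log w),\qquad\Phi^*/\Phi=O(1/n).$$
As $(n,g)$ moves to $(n-i,g-j)$, with $i,j$ complex and $\delta|i|+|j|\le cw$, the functions $\delta^{-1}\log\zeta$ (with $\delta$ held fixed), $\log x$ and $\log(\Phi_0/\Omega)$ are analytic and vary by $O(1)$. The bound on $\varkappa$ persists there. The bound on $\varkappa$ and these analytic properties also hold for $\Phi^*$.

*Proof:* The first and third estimates follow from (4.2) and Lemma 3.2.

In (4.1), integration over $x$ at fixed $\zeta$ produces Gamma functions. It leaves an integral over $\tau$ with phase $2g\phi-n\tau$. By Lemma 3.2, on a disc of radius $c\delta$ about $\tau$, the logarithms of $\phi_{\tau\tau}$, of $u/A$ and of the leading amplitude are analytic and vary by $O(1)$. The second term of the amplitude has relative size $O(1/(x\delta^{5/4}))=O(w^{-1}\log w)$. By Cauchy's estimates, the other contributions to $\varkappa$ are $O(1/g+1/(g\delta^2\phi_{\tau\tau}))=O(1/w)$.

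Finally, the saddle equation is $u/A=v/2g$, and the derivative of $\log(u/A)$ with respect to $\tau$ has order $1/\delta$. On the stated polydisc $\log(v/2g)$ varies by $O(c)$, so $\tau$ stays in the disc. ∎

Extract the coefficient of index $(n,g)$ from (3.2), and divide by $N+2$ or $N+1$. This expresses $X_{n,g}$ as a sum of products of two or three coefficients $X_{n_a,g_a}$, with $\sum n_a=n$ and $\sum g_a=g-j$. The shifts lower the degree in $x$ by $m=2j+1$. Since no shift exceeds $1$, each product has a non-negative weight of at most
$${C\over n}\binom{v+2+m}m.\tag{4.3}$$
In each product choose a *main factor* of largest genus, with index $(n-i,g')$. Let $d$ be the total genus of the other factors, and put $\ell=\delta i+j+d$.

At a good point, call a term *near* if $d=0$ and $\ell\le w^{1/20}$. Regarded as linear in their main factors, the near terms define a positive operator $\mathcal L$. Thus
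$$X=\mathcal LX+\mathcal R,$$
where $\mathcal R$ is the sum of the other terms. The term of $\mathcal L$ with $i=j=0$ has coefficient less than $1$.

Normalize the terms of $\mathcal L\Phi$ to have sum $1$, and regard them as the probabilities of a random *step* $(i,j)$, which may also change the type. By (4.3) and Lemma 4.2, the terms of $\mathcal L\Phi/\Phi$ are bounded by a constant times
$$\bar\pi(i,j)={(\zeta/\zeta_c)^i\over(i+1)^{3/2}}\,{u^{2j+1}\over(2j+1)!\,\sinh u}.$$
This order is attained for $i=0$. For odd $k$ and $\zeta$ near $\zeta_c$, it is also attained by the step $(1,0)$, which changes the type.

**Lemma 4.3:** At good points, $\mathcal L\Phi=\big(1+O(\delta^{1/2}w^{-7/4})\big)\Phi$. The same holds for $\Phi^*$.

*Proof:* By Lemma 4.2 and Cauchy's estimates, for a near step and either type,
$$\Phi(n-i,g-j)=\Phi_0(n,g)\,\zeta^ix^{-2j}\big(1+\varkappa+T+O(\ell w^{-9/5})\big).$$
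Here $T=O((\ell+\ell^2)/w)$ is homogeneous of degree $-1$ in $(n,g)$.

Before division by $N+2$ or $N+1$, the multiplier of this quantity is a polynomial in $v$ of degree at most $m$. It is formed from binomial coefficients in the degrees of the factors, which are $v-pi+2j+O(1)$ and $O(i+1)$. Its term of degree $m-h$ is therefore
$$O\left((i+1)^{-3/2}\zeta_c^{-i}\,{v^m\over m!}\Big({Cm(m+i)\over v}\Big)^h\right).$$
Unless $i=j=0$, we have $(m+i)/v=O(\ell/w)$. So each term of $\mathcal L\Phi/\Phi_0$ is the sum of a part homogeneous of degree $0$, a part homogeneous of degree $-1$, and an error $O(\bar\pi\,\ell\,w^{-9/5})$. For $i=j=0$, the error is $O(\delta w^{-9/5})$.

Now $\sum\bar\pi\,\ell=O(\delta^{1/2}\log w)$. Extending the sums of the homogeneous parts to all $(i,j)$ costs $O(\delta^{1/2}\exp(-cw^{1/20}))$. Hence
$$(\mathcal L\Phi-\Phi)/\Phi_0=E_0+E_1+O(\delta^{1/2}w^{-7/4}),$$
where $E_h$ is homogeneous of degree $-h$.

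To see that $E_0=E_1=0$, let $(n,g)\to\infty$ along a fixed ray. For all near steps, $\Phi(n-i,g-j)$ agrees, to relative order $n^{-2}$, with the corresponding integral (4.1) over the chain belonging to $(n,g)$. These integrals behave like coefficients. Multiplication by a monomial shifts their indices, and $\mathcal E$ and $\partial_x$ act as they do on coefficients, up to exponentially small boundary terms.

On the chain, truncating the series for $r$, $s$ and the shifts to near terms makes an error smaller than any power of $n$. Also, the integral of the absolute value has the same order as the integral. Lemma 4.1 therefore gives $(\mathcal L\Phi-\Phi)/\Phi_0=O(n^{-2})$ along the ray. This forces $E_0=E_1=0$. ∎

We next turn $\Phi$ into a supersolution. For $g\ge1$, put
$$B=n^\eta\max(v,n^\eta)^{-1/2}-g^{-1/4},\qquad\tilde\Phi=e^B\Phi,\qquad\tilde\Phi^*=e^B\Phi^*.$$

**Lemma 4.4:** At good points with $g$ large, $\mathcal L\tilde\Phi\le(1-c\,\delta^{1/2}w^{-3/2})\,\tilde\Phi$. The same holds for $\tilde\Phi^*$.

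*Proof:* A near step changes $v$ by $2j-pi$. It increases $B$ by at most $y_1-y_2$, where
$$y_1=Cn^\eta v^{-3/2}\,i,\qquad y_2=c\,(n^\eta v^{-3/2}+g^{-5/4})\,j.$$
Both quantities are small, so $e^{y_1-y_2}\le1+2y_1-y_2/2$. From the comparison with $\bar\pi$, we have ${\rm Ex}[i]=O(\zeta\delta^{-1/2})$ and ${\rm Ex}[j]\ge c\delta^{1/2}$.

If $\zeta$ is below a small constant, then $v\asymp w$ and ${\rm Ex}[2y_1-y_2/2]\le-cw^{-3/2}$. Otherwise $v\asymp n$ and $w\asymp g$. In that case ${\rm Ex}[y_1]=O(\delta^{1-\eta}g^{\eta-3/2})$, which is negligible beside ${\rm Ex}[y_2]\ge c\delta^{1/2}g^{-5/4}$. In both cases the gain exceeds the error in Lemma 4.3. ∎

## 5. Comparison

For $0<v\le N^{1/100}$, Lemma 3.2(b) gives
$$v=x\log(N/x)+o(1),\qquad\Omega\sim(N/e)^{pn}\,x^{-v}(eN/x)^x.\tag{5.1}$$
For $v\le0$, define $\Omega=(N/e)^{pn}$. At points with $g\ge1$ that are not regular, define $\Phi=\Omega n^{-3/2}$.

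By (3.4), Theorem 1.1, (5.1) and the inequality $c(N,t)\le x^{-t}(x)_N$, we have
$$X_{n,g}\le N^C\Phi\quad\text{and}\quad B\ge n^{\eta/2}-1\qquad\text{whenever }v<n^\eta.\tag{5.2}$$
Let $K_0=1$. For $g\ge1$, let $K_g$ be the supremum of $1$ and of the ratios $X/\tilde\Phi$, over all points of positive genus that have genus at most $g$ or have $v<n^\eta$. This is finite by Lemma 3.3 and (5.2).

**Lemma 5.1:** For every index $(n',g')$ with $g'\ge1$, and every $\zeta\in(0,\zeta_c)$,
$$\tilde\Phi(n',g')\le C\,\delta^{3/2}\,\omega^{-1}\exp(Cg'^{\,\eta/2})\,\zeta^{-n'}q(g')A^{-2g'}.$$

*Proof:* Let $v'=pn'-2g'$. We have
$$\Omega(n',g')\le C\omega^{-1}\zeta^{-n'}q(g')A^{-2g'}.$$
For $v'>0$ this follows from minimality, and for $-1/2\le v'\le0$ from $A\le(p/k)\omega^{-2}$.

Also $\tilde\Phi\le Cn'^{-3/2}\exp(Cg'^{\,\eta/2})\,\Omega$. Indeed, $B$ and the extra factor in Lemma 4.2 are bounded unless $n'=O(g')$. This proves the lemma when $n'\delta\ge c$.

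If $n'\delta<c$, apply the bound on $\Omega$ at $\zeta_c(1-1/2n')$ instead of $\zeta$. By Lemma 3.2(a), this gains a factor $O\big((Cn'\delta)^{5g'/2}\big)=O\big((n'\delta)^{3/2}\big)$. ∎

**Lemma 5.2:** Let $(n,g)$ be good, with $g$ large. Let $K\ge1$ bound $X/\tilde\Phi$ at all indices $(n',g')$ with $n'\le n$ and $1\le g'\le g$. Then
$$\mathcal R\le C\delta^{1/2}\tilde\Phi\,\Big(w^{-7/4}K+g\sum_{2\le d\le2g/3}\varpi_d\,K_{g-d}\,\bar K_d\Big),$$
where $\varpi_d=\min(3/4,\,3d/g)^{2d}$ and $\bar K_d=\max_aK_aK_{d-a}$.

*Proof:* We bound the factors and the weight of a term separately, and then sum.

A main factor with $g'\ge1$ satisfies
$$\tilde\Phi(n-i,g')\le C\,\tilde\Phi(n,g)\,\zeta^iA^{2(j+d)}\,{q(g')\over q(g)}\,e^{C\ell/\sqrt w}.\tag{5.3}$$
For $\ell\le cw$, this follows from the minimality of $\Omega$ and Lemma 4.2, since $B$ increases by at most $Cn^\eta v^{-3/2}i\le C\ell/\sqrt w$. For $\ell>cw$, it follows from Lemma 5.1, since $\omega^{-2}=O((g/w)\log w)$ and
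$$(\delta n)^{3/2}\,\omega^{-1}\exp(Cg^{\eta/2})\le e^{C\sqrt w}.$$

For another factor, of genus $g_1\ge1$, apply Lemma 5.1 at $\zeta e^{c\delta}$ with $c$ small. Since $\phi_\tau=O(1/\delta)$, this gives
$$\sum_{n_1}X_{n_1,g_1}\zeta^{n_1}e^{C\delta n_1/\sqrt w}\le CK_{g_1}\,\delta^{1/2}\omega^{-1}(1.1)^{g_1}q(g_1)A^{-2g_1}.\tag{5.4}$$
For a factor of genus zero, the corresponding sum is $O(1)$.

We have $A^{2j}q(g-j)/q(g)\le x^{-2j}e^{2j^2/g}$. With (4.3), this shows that $j$ enters through
$$J_j={1\over n}\binom{v+2+m}m\,x^{-2j}\exp\big(2j^2/g+Cj/\sqrt w\big).$$
For $j\le w^{1/20}/2$, we have $J_j=O(u^m/(m!\sinh u))$. For larger $j$, the bound $\binom am\le(ea/m)^m$ gives
$$J_j\le(x/n)\,(Cu/w^{1/20})^m\le\delta^{1/2}e^{-10j}.$$
In particular, $\sum J_j=O(1)$.

We now sum the three kinds of terms, relative to $\tilde\Phi(n,g)$.

*Terms whose factors all have genus zero.* These have $j=g$, and contribute $O(J_g)$.

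*Other terms with $d=0$.* These have $\delta i>w^{1/20}/2$ or $j>w^{1/20}/2$. They contribute $O\big(K\delta^{1/2}\exp(-cw^{1/20})\big)$.

*Terms with $d\ge1$.* Let $g_1+g_2=d$ be the genera of the other factors, and put $q(0)=1$. Then $d\le\frac23(g-j)$, and
$${q(g')q(g_1)q(g_2)\over q(g-j)}\le\Big({d\over g-j}\Big)^{2d}.$$
For $j\le g/2$, this is at most $\min(2/3,2d/g)^{2d}$. For $j>g/2$, the factor $e^{-10j}$ yields the same bound, since $(2d/g)^{2d}\ge e^{-g}$. Passing to $\varpi_d$ absorbs the factors $(1.1)^d$ and $e^{Cd/\sqrt w}$, and the number of choices of $g_1$.

By (5.3) and (5.4), the terms with $d=1$ contribute $O(K\delta^{1/2}\omega^{-1}g^{-2})=O(K\delta^{1/2}w^{-7/4})$. Those with a given $d\ge2$ contribute $O(\delta^{1/2}\omega^{-2}\varpi_dK_{g-d}\bar K_d)$, and $\omega^{-2}=O(g)$. ∎

**Lemma 5.3:** The sequence $K_g$ is bounded. Hence $\mathcal R=O(\delta^{1/2}w^{-7/4}\,\tilde\Phi)$ at good points with $g$ large.

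*Proof:* Let $g$ be large, and maximize $X/\tilde\Phi$ over the finite set $n'\le n$, $1\le g'\le g$. If the maximum exceeds $K_{g-1}$, it is attained at a good point of genus $g$. Apply Lemmas 4.4 and 5.2 there, and then let $n\to\infty$. We obtain
$$K_g\le\max\Big\{K_{g-1},\ Cg^{5/2}\sum_{2\le d\le2g/3}\varpi_dK_{g-d}\bar K_d\Big\}.$$
Since $\sum\varpi_d=O(g^{-4})$, induction shows that $K_g\le\varrho^{\,g}$ for some $\varrho$. Put $\varrho_*=\limsup K_g^{1/g}$, and choose $\theta>0$ with $9\theta^2\varrho\le1/2$.

The terms with $d\le\theta g$ contribute $O(g^{-3/2})K_{g-1}$. The others have $\varpi_d\le(3/4)^{2\theta g}$, and contribute at most $(e^{-c}\varrho_*)^g$ for large $g$. Thus
$$K_g\le\max\{K_{g-1},\,2(e^{-c}\varrho_*)^g\}.$$
This forces $\varrho_*=1$, and then shows that $K_g$ is eventually constant. ∎

**Lemma 5.4:** For large $g$, the limit $U(g)=\lim_{n\to\infty}X_{n,g}/\Phi(n,g)$ exists and is independent of the type. Moreover, $U(g)$ tends to a finite limit $U$ as $g\to\infty$.

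*Proof:* By Lemmas 3.2(a) and 3.3,
$$X/\Phi=U_X(g)+U_X^{(1)}(g)\,n^{-1/2}+O_g(1/n).$$
By Lemmas 4.3 and 5.3, $X/\Phi$ differs from its expected value after one step by $O(\delta^{1/2}g^{-7/4})$.

Keep $g$ fixed and let $n\to\infty$, so that $\delta\asymp g/n$. The probability $\pi_1$ that $j=1$ has order $\delta^{1/2}$, and the probability that $j\ge2$ is $O(\delta)$. We have $i\le n/2$ and ${\rm Ex}[i]=O(\sqrt n)$, so the expected change in $n^{-1/2}$ is $O(1/n)$.

For odd $k$, the probability $\pi_0$ of passing to the other type $\bar X$ with $j=0$ is bounded below. The terms of order $1$ therefore give $U_R=U_S$. The terms of order $n^{-1/2}$ give
$$\pi_0\big(U^{(1)}_X-U^{(1)}_{\bar X}\big)n^{-1/2}+\pi_1\big(U(g)-U(g-1)\big)=O(\delta^{1/2}g^{-7/4})+o(n^{-1/2}).$$
For even $k$, the first term is absent. For odd $k$, it cancels when we divide by $\pi_0$ and add the equations for the two types, taken at $n$ and $n+1$. In both cases $U(g)-U(g-1)=O(g^{-7/4})$, which is summable. ∎

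*Proof of Theorem 1.2:* By Lemmas 4.3 and 5.3, at good points with $g$ large,
$$|X-U\Phi|\le\mathcal L|X-U\Phi|+C\delta^{1/2}w^{-7/4}\tilde\Phi.$$
Fix $\theta>0$, and put $\Psi=3\theta\tilde\Phi+K\tilde\Phi^*$, with $K\ge0$ still to be chosen. By Lemma 4.4, if $g_1$ is large enough in terms of $\theta$, then
$$\Psi\ge\mathcal L\Psi+C\delta^{1/2}w^{-7/4}\tilde\Phi$$
at all good points with $g\ge g_1$. We may also assume that $|U(g)-U|\le\theta/2$ for $g\ge g_1/2$.

Consider the regular points with $g\ge g_1/2$ at which $g<g_1$ or $v<n^\eta$. By Lemma 5.4 and (5.2), all but finitely many of them satisfy $|X-U\Phi|\le3\theta\tilde\Phi$. Choose $K$ so that $|X-U\Phi|\le\Psi$ at the exceptions.

Induction on $n+g$ now gives $|X-U\Phi|\le\Psi$ at every regular point with $g\ge g_1/2$. If $g\to\infty$ and $v\ge n^{3\eta}/2$, then $B\to0$ and $\Phi^*/\Phi\to0$. Since $\theta$ is arbitrary, $X/\Phi\to U$ uniformly in this range.

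Next suppose that $v\ge n^{3\eta}$, and extract $N(N+2)F_{n,g}$ from (3.3). The weights are as in (4.3), but with $m=2j$ and without the factor $1/n$. The proof of Lemma 5.2, with $\cosh u$ as the normalizing factor, shows that the terms that are not near sum to $o(\Phi\cosh u)$. The near terms sum to
$$(U+o(1))\big((2r+2r\cosh u+4s^2)\Phi_0^R+8rs\,{\rm ch}\;\Phi_0^S\big)=(U+o(1))\,(\lambda+s)^2\,\Phi_0^R.$$
Since $N=x(\lambda+s)Y$, we obtain
$$F_{n,g}=(U+o(1))\,{\sqrt r\;\Omega\,x^{-5/2}\over2g\,Y^{5/2}\sqrt{|M_y|\,\phi_{\tau\tau}}}.\tag{5.5}$$

It remains to find $U$ and to treat smaller $v$. Suppose that $v/\log N\to\infty$ and $v\le N^{1/100}$, so that $x\to\infty$. By Lemma 3.2(b), we have $r\to1$, $Y^2\sim N/x$, $|M_y|Y\to2p$ and $4g^2\phi_{\tau\tau}\sim nv/p$. The fraction in (5.5) is therefore asymptotic to
$${\Omega\,x^{-3/2}\over N\sqrt{2nv}}.$$

On the other hand, by (5.1), the distribution $c(N,j)x^j/(x)_N$ has mean $v+O(1)$ and variance asymptotic to $v$. The local limit theorem for sums of independent indicators gives
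$${c(N,v+2)\over N!}\sim{x^{-v-2}\over\sqrt{2\pi v}}\,{N^{x-1}\over\Gamma(x)}.$$
Theorem 1.1, (2.3), (5.1) and Stirling's formula then yield
$$F_{n,g}\sim{\Omega\,x^{-3/2}\over\pi^{3/2}N\sqrt{nv}}.$$
So (5.5) holds in this range with the constant $\sqrt2\,\pi^{-3/2}$. The two ranges overlap, because $3\eta<1/100$. Hence $U=\sqrt2\,\pi^{-3/2}$, and Stirling's formula turns (5.5) into the statement of the theorem. ∎

## 6. Large Deviations

*Proof of Theorem 1.3:* We first show that, with $t=v+2$,
$$F_{n,g}/f_n\le e^{O(t+\log N)}\big(\log(2N/t)/t\big)^t,\tag{6.1}$$
and that the reverse inequality also holds when $t\le pn/2$.

For $t\le N^{1/100}$, this follows from Theorem 1.1 and the standard estimate $c(N,t)/N!=e^{O(t+\log N)}(\log N/t)^t$. For larger $t\le pn/2$, it follows from (5.5), since $x\asymp v/\log(2N/v)$ and
$$\log\Omega=pn\log(N/e)-v\log x+O(v).$$
For $t>pn/2$, the bound (6.1) amounts to $F_{n,g}\le C^nn^{2g}$. This follows from (5.5) for large $g$, and from Lemma 3.3 and (3.3) for bounded $g$.

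Let $F_a(x)$ be the coefficient of $z^a$ in $F$, where $x\ge1$ is again a free variable. Summing (6.1) over the genus gives
$$F_a(x)\le f_a\,(2ka/x)^{Cx}\quad(x\le ka),\qquad F_a(x)\le C^ax^2(a+x)^{pa}.\tag{6.2}$$
By (2.3), with $f_0=1$,
$$f_{n-m}/f_n=e^{O(m)}N^{-pm}.\tag{6.3}$$

Fix a small $\theta>0$, and let $1\le x\le\theta N$. In $f_nG_n(x)=[z^n]e^F$, there are fewer than $1/\theta$ components with more than $\theta n$ faces. Apply the first bound of (6.2) to these components, together with $f_af_{a'}=O(f_{a+a'})$ and (6.3). Apply the second bound to the other components. This gives
$$G_n(x)\le(2N/x)^{Cx}\exp\Big(x^2\sum_{a_0\le a\le\theta n}\big(C(a+x)/N\big)^{pa}\Big)\le(2N/x)^{Cx}\exp\big(Cx^{v_0}N^{2-v_0}\big).$$
Put
$$x_*=\min\big\{t/\log(2N/t),\ (N^{v_0-2}t)^{1/v_0}\big\},\qquad x=\max(1,x_*).$$
Since $t\ge\log N$, we have $x\asymp x_*$, and the last bound on $G_n(x)$ is $e^{O(t)}$. Hence
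$$\Pr[V\ge t]\le x^{-t}G_n(x)\le e^{O(t)}x_*^{-t},$$
which is the required upper bound.

If $x_*$ equals the first expression, then $t=o(N)$. The lower bound then follows from the reverse of (6.1), applied to whichever of $\lceil t\rceil$ and $\lceil t\rceil+1$ has the correct parity.

Otherwise put $m=\lceil t/v_0\rceil$. Count the surfaces that consist of $m$ smallest spheres and, if any polygons remain, one further component. The probability of connectedness is bounded below, by the proof of Theorem 1.1 with $x=1$. Thus (6.3) gives
$$\Pr[V\ge t]\ge{c^m\over(m+1)!}\,{f_{n-ma_0}\over f_n}\ge e^{-Ct}\,(N^{v_0-2}t)^{-t/v_0}.$$
This completes the proof. ∎

## 7. Moments

*Proof of Theorem 1.4:* Let $x$ be complex with $|x-1|\le1/2$, and divide (2.1) by $(x)_N/N!$. The partition $(N)$ contributes $1$.

A partition with $1\le m<300$ and a long first row contributes $O(N^{\lfloor m/2\rfloor+\lfloor m/3\rfloor-m})=O(1/N)$. One with $0\le m<300$ and a long first column contributes $O(N^{-2\,{\rm Re}\,x})=O(1/N)$. Since $(|x|)_N/|(x)_N|=O(N)$, Lemma 2.1 shows that the remaining partitions contribute $O(N^{-4})$. Hence
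$$G_n(x)={(x)_N\over N!}\big(1+O(1/N)\big).$$

The first factor is the generating function for the number of cycles of a uniform permutation. Put $x=e^\theta$, take logarithms, and apply Cauchy's estimates on a fixed disc about $\theta=0$. This compares the cumulants to within $O(1/N)$. For the uniform permutation, the first two cumulants are $\sum_{j\le N}1/j$ and $\sum_{j\le N}(1/j-1/j^2)$, which gives the stated formulas. ∎
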